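\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts,enumerate}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remarks}{Remarks}

\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\U}{\mathbb U}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\Pone}{\mathbb P^1}
\newcommand{\CI}{\mathcal I}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CR}{\mathcal R}
\newcommand{\CS}{\mathcal S}
\newcommand{\FM}{\mathfrak M}
\newcommand{\eps}{\varepsilon}
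\newcommand{\wh}{\widehat}

\begin{document}

\title[A local-global principle for generalized Pythagorean pairs]{A local-global principle for partition regularity of generalized Pythagorean pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all non-zero integers $a,b,c$ for which every finite coloring of the positive integers admits a solution of $ax^2+by^2=cz^2$ with $x,y$ distinct and of the same color. This happens exactly when, in each completion of $\Q$, one of $ac$, $bc$, $(a+b)c$ is a square. In particular, we prove a conjecture of Frantzikinakis, Klurman, and Moreira, whose open cases, such as $x^2+y^2=2z^2$, were known only under an Elliott-type conjecture for two irreducible quadratic forms. We bypass that conjecture by constructing a sparse averaging scheme along which the relevant correlations can be estimated unconditionally.
\end{abstract}

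\subjclass[2020]{Primary: 05D10; Secondary: 11N37, 11B30, 37A44.}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
Rado's theorem \cite{R} tells us which linear equations have a monochromatic solution in every finite coloring of $\N$. No such result is known for
\begin{equation}\label{E:abc}
ax^2+by^2=cz^2,
\end{equation}
and the case $a=b=c=1$ is an open problem of Erd\H os and Graham. That case has been settled for two colors \cite{HKM,L} and for colorings generated by multiplicative functions \cite{FKM1,FM,AM}.

For arbitrary colorings, progress has come from asking that just two of the variables share a color. Frantzikinakis and Host \cite{FH} achieved this for $x,y$ when all three of
\[
ac,\qquad bc,\qquad (a+b)c
\]
are non-zero squares. Frantzikinakis, Klurman, and Moreira \cite{FKM1} dropped the condition on $(a+b)c$, thereby covering Pythagorean pairs, and conjectured that one square among the three is enough. In \cite{FKM2} they proved this when the square is $ac$ or $bc$. In the remaining case both $x$ and $y$ are parametrized by irreducible quadratic forms. There they obtained the conclusion assuming an Elliott-type conjecture, which includes the open assertion that the Liouville function has mean zero on the values of $(m^2+n^2)(m^2+2n^2)$. The survey \cite{F} discusses this obstacle in detail.

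In this article we settle the remaining case unconditionally. We also show that the conjectured sufficient condition is not necessary, and we find the exact one.

\subsection{Partition and density regularity of pairs}
Equation \eqref{E:abc} is \emph{partition regular with respect to $x,y$} if for every finite coloring of $\N$ it has a solution in $\N$ with $x,y$ distinct and of the same color. A \emph{multiplicative F\o lner sequence} is a sequence $\Phi=(\Phi_N)$ of finite subsets of $\N$ with $|\Phi_N\cap x\Phi_N|/|\Phi_N|\to1$ for all $x\in\N$. We put $\bar d_\Phi(\Lambda):=\limsup_N|\Lambda\cap\Phi_N|/|\Phi_N|$. The equation is \emph{density regular with respect to $x,y$} if it has a solution in $\N$ with distinct $x,y\in\Lambda$ whenever $\bar d_\Phi(\Lambda)>0$ for some such $\Phi$.

A \emph{place} $v$ is a prime or $\infty$, and $\Q_\infty:=\R$. We count $0$ as a square.

\begin{theorem}\label{T:Main}
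For non-zero $a,b,c\in\Z$ the following are equivalent.
\begin{enumerate}[\upshape(i)]
\item Equation \eqref{E:abc} is partition regular with respect to $x,y$.
\item Equation \eqref{E:abc} is density regular with respect to $x,y$.
\item For every place $v$, at least one of $ac$, $bc$, $(a+b)c$ is a square in $\Q_v$.
\end{enumerate}
\end{theorem}

\begin{remarks}
$\bullet$ Condition (iii) holds if one of the three numbers is a perfect square. This proves \cite[Conjecture~1]{FKM2}.

$\bullet$ Three equations are singled out as undecided in \cite[Section~1.4]{FKM2}. For $x^2+17y^2=34z^2$ the three numbers are $34,2,17$ up to squares. None is a perfect square, yet (iii) holds: $17$ is a square in $\Q_2$, $2$ is a square in $\Q_{17}$, and the three Legendre symbols at any other prime have product $1$. So this equation is partition regular with respect to $x,y$. The equations $8x^2+3y^2=66z^2$ and $5x^2+7y^2=105z^2$ are not, as (iii) fails at $11$ and at $3$ respectively.
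\end{remarks}

For the pair $x,z$ the three numbers become $-ab$, $bc$, $(c-a)b$, and symmetrically for $y,z$. This gives the following, which settles what remained of \cite[Problem~2]{FKM1}.

\begin{corollary}
Let $a,b,c\in\N$ satisfy Rado's condition $c\in\{a,b,a+b\}$. Then \eqref{E:abc} is partition and density regular with respect to each of the three pairs of variables. In particular, this holds for $x^2+y^2=2z^2$ and $x^2+2y^2=z^2$.
\end{corollary}

\subsection{Parametric reformulation of the main result}
Theorem~\ref{T:Main} comes from a statement about quadratic forms, which applies to non-diagonal equations as well.

\begin{theorem}\label{T:Param}
Let $R$ be the quotient of two non-proportional irreducible binary quadratic forms over $\Q$, and let $\CR$ be the set of positive values of $R$ on $\Pone(\Q)$. Consider the condition
\begin{equation}\label{E:Local}
R(\Pone(\Q_v))\cap\{0,1,\infty\}\neq\emptyset\quad\text{for every place }v.
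\end{equation}
If \eqref{E:Local} holds, then for all $\Lambda\subset\N$, $\Phi$, and $\eps>0$ there are infinitely many ratios $x/y\in\CR$ with
\[
\bar d_\Phi(x^{-1}\Lambda\cap y^{-1}\Lambda)\geq\bar d_\Phi(\Lambda)^2-\eps.
\]
If \eqref{E:Local} fails, then some finite coloring of $\N$ has no monochromatic $x,y$ with $x/y\in\CR$.
\end{theorem}

Here $x^{-1}\Lambda:=\{k\in\N\colon kx\in\Lambda\}$, and the density on the left depends only on $x/y$. Quotients of linear polynomials in one integer variable are studied in \cite{CMT,LT}.

The negative assertion follows from the next lemma, applied to $Z=R(\Pone(\Q_v))$.

\begin{lemma}\label{L:Color}
If $Z\subset\Q_v^\times\setminus\{1\}$ is compact, then some finite coloring of $\N$ has no monochromatic $x,y$ with $x/y\in Z$.
\end{lemma}
\begin{proof}
If $|s|_v$ is large, the image of $Z$ in the compact group $\Q_v^\times/s^\Z$ misses a neighborhood of the identity. Cut this group into finitely many small pieces and color $x$ by the piece containing its image.
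\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Main} assuming Theorem~\ref{T:Param}]
Clearly (ii) implies (i). Suppose (iii) fails at $v$. The points $x/y\in\Pone(\Q_v)$ for which $c(ax^2+by^2)$ is a square form a compact set avoiding $0,1,\infty$, so (i) fails by Lemma~\ref{L:Color}.

Suppose (iii) holds. If $ac$ or $bc$ is a perfect square, then (ii) is \cite[Theorem~1.9]{FKM2}. Assume neither is. By (iii) the conic \eqref{E:abc} has a point over each $\Q_v$, hence over $\Q$ by the Hasse--Minkowski theorem. So it is parametrized by three linearly independent binary quadratic forms. Those giving $x$ and $y$ are irreducible, as the conic has no rational point with $xy=0$. For their quotient, (iii) is exactly \eqref{E:Local}. Discarding the finitely many ratios with $x=y$ or $z=0$, we get from Theorem~\ref{T:Param} a solution $x,y,z\in\N$ with $x\ne y$ and some $k\in x^{-1}\Lambda\cap y^{-1}\Lambda$. Then $(kx,ky,kz)$ is the required solution.
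\end{proof}

\subsection{Further directions}
Theorem~\ref{T:Main} completes the problem of pairs for \eqref{E:abc}, but it falls short of the Erd\H os--Graham problem. Our argument starts from a spectral representation that is specific to pairs, and it gives no monochromatic triples. Nor do we prove the Elliott-type conjecture of \cite{FKM2}, which concerns averages over boxes. Since our averages live on sparse sets, we do not show that the good parameters in Theorem~\ref{T:Param} have positive density in $\Z^2$.

\subsection{Notation}
We write $\U$ for the closed unit disk, $\T:=\R/\Z$, $e(t):=e^{2\pi it}$, and $\|t\|$ for the distance from $t$ to $\Z$. The letter $p$ denotes a prime. We use $\PP$ and $\E$ for probability and expectation, and $\E_{m\in\CI}$ for the average over a finite set $\CI$. The sum $\sum_a^*$ runs over the reduced residues modulo $q$, and $q\sim Q$ means $Q\le q<2Q$. The compact group of completely multiplicative functions of modulus one is $\CM$. We extend each $f\in\CM$ to an even multiplicative function on $\Q$, with $f(0):=0$.

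\section{Roadmap to the proofs}

Rescaling the second variable, we may and do assume that
\begin{equation}\label{E:Forms}
R=\kappa\,\frac{P_1}{P_2},\qquad P_i(m,n)=m^2+\tau_imn+\nu_in^2,\qquad \tau_i,\nu_i\in\Z,\quad\kappa\in\Q^\times,
\end{equation}
where $P_1,P_2$ are distinct and irreducible.

\subsection{Reduction to a positivity property for multiplicative functions}
The first step is that of \cite{FH} and \cite[Section~2.1]{FKM1}. Pass to a subsequence of $\Phi$ along which $\Lambda$ has density $\bar d_\Phi(\Lambda)$ and all the sets $x^{-1}\Lambda\cap y^{-1}\Lambda$ have a density. By Bochner's theorem these densities equal $\int_\CM f(x/y)\,d\sigma(f)$ for a finite positive measure $\sigma$, and $\sigma(\{1\})\ge\bar d_\Phi(\Lambda)^2$. So Theorem~\ref{T:Param} follows from the next result.

\begin{theorem}\label{T:Positive}
Assume \eqref{E:Local}. For every finite positive Borel measure $\sigma$ on $\CM$ and every finite set $E$,
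\[
\sup_{r\in\CR\setminus E}\Re\int_\CM f(r)\,d\sigma(f)\geq\sigma(\{1\}).
\]
\end{theorem}

\subsection{Proof plan for Theorem~\ref{T:Positive}}
Let $\CS_i$ be the set of primes modulo which $P_i$ has two distinct linear factors. For $g\colon\N\to\U$ put
\[
\Delta_i(g)^2:=\sum_{p\in\CS_i}\frac{|g(p)-1|^2}{p}.
\]
As in \cite{FKM2}, we call $f\in\CM$ \emph{$P_i$-pretentious} if $\Delta_i(f\bar\chi n^{-it})<\infty$ for some Dirichlet character $\chi$ and real $t$, and \emph{$P_i$-aperiodic} otherwise. In the first case, if $K$ is at least the modulus of $\chi$, we define $f_K\in\CM$ by
\[
f_K(p):=1\quad(p\le K),\qquad f_K(p):=f(p)\overline{\chi(p)}p^{-it}\quad(p>K).
\]
Then $\Delta_i(f_K)\to0$ as $K\to\infty$.

A \emph{target} is a tuple $(s_v)$, indexed by $\infty$ and the primes up to $K$, with $s_v\in R(\Pone(\Q_v))\cap\Q_v^\times$ and $s_\infty>0$. The heart of the article is the construction of the following random elements of $\CR$.

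\begin{proposition}\label{P:Ratios}
Let $K$ be large and $\eps>0$ small in terms of $R$, and let finitely many targets be given. For each of them there is a sequence $(\mathbf r_J)$ of finitely supported random elements of $\CR$ with the following properties. The implied constants depend only on $R$.
\begin{enumerate}[\upshape(i)]
\item $|\mathbf r_J/s_v-1|_v\ll\eps$ for all $v$ in the index set, and $\PP(\mathbf r_J=r)\to0$ for each fixed $r$.
\item If $f$ is $P_2$-aperiodic, then $\limsup_J|\E f(\mathbf r_J)|\ll K^{-1/4}+\eps^{1/2}$.
\item If $f$ is $P_1$-aperiodic and $P_2$-pretentious, with $\chi$ of modulus at most $\min(K,1/\eps)$, then
\[
\limsup_J|\E f(\mathbf r_J)|\ll\Delta_2(f_K)+K^{-1/2}+(1+|t|)\eps.
\]
\item If $g\in\CM$ and $g(p)=1$ for $p\le K$, then there are $Z_J\in\U$, the same for all the targets, with
\[
\limsup_J|\E g(\mathbf r_J)-Z_J|\ll\Delta_1(g)+\Delta_2(g)+K^{-1/2}+\eps.
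\]
\end{enumerate}
\end{proposition}

We have no control over $Z_J$. We remove it by averaging over the targets, which is a version of the averaging over $Q$ introduced in \cite{FKM1,FKM2}.

\begin{proof}[Proof of Theorem~\ref{T:Positive} assuming Proposition~\ref{P:Ratios}]
If $R$ has a zero or a pole over $\Q_v$, then it is simple, so $R(\Pone(\Q_v))$ contains a neighborhood of $0$ or of $\infty$. At such places we take $s_p:=p^{\pm j_p}$ and $s_\infty:=\exp(\pm\sqrt{j_\infty})$, with suitable fixed signs. The integers $j_v$ run independently over $(L,2L]$, with $L$ large in terms of $K$. At the other places \eqref{E:Local} allows us to take $s_v:=1$.

Let $\mathcal A(f)$ be the average of $\E f(\mathbf r_J)$ over these targets. It is continuous in $f$, bounded by $1$, and $\mathcal A(1)=1$. Since $\PP(\mathbf r_J\in E)\to0$, by Fatou's lemma it suffices to show that every $f\in\CM$ satisfies
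\begin{equation}\label{E:Liminf}
\liminf_{K\to\infty}\,\liminf_{L\to\infty}\,\liminf_{\eps\to0}\,\liminf_{J\to\infty}\,\Re\mathcal A(f)\geq0,
\end{equation}
where $\eps\to0$ along a sequence. If $f$ is $P_1$- or $P_2$-aperiodic, this follows from (ii) and (iii).

Otherwise we have data $\chi_1,t_1$ on $\CS_1$ and $\chi_2,t_2$ on $\CS_2$. Up to finitely many primes, $\CS_i$ is the set where a quadratic character $\phi_i$ equals $1$. Compare the data on $\CS_1\cap\CS_2$ using the prime number theorem in progressions. We find that $t_1=t_2$, and that $\chi_1\bar\chi_2$ is induced by a member of the group generated by $\phi_1,\phi_2$. Since $\chi_i$ may be multiplied by $\phi_i$, one pair $\chi,t$ works on both $\CS_1$ and $\CS_2$.

Let $q$ be the modulus of $\chi$ and let $K\ge q$. Factoring $\chi$ into characters of prime power modulus, we can write, for positive rational $r$,
\[
f(r)=f_K(r)\,h_\infty(r)\prod_{p\le K}h_p(r).
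\]
Here $h_\infty(r)=r^{it}$, each $h_p$ is a continuous character of $\Q_p^\times$, and $h_p(p)=f(p)\overline{\chi(p)}p^{-it}$ for $p\nmid q$. By (i), as $\eps\to0$ we may replace $h_v(\mathbf r_J)$ by $h_v(s_v)$. As $L\to\infty$, the average of each $h_v(s_v)$ tends to $0$ or $1$.

Suppose that $f(p)\ne\chi(p)p^{it}$ for some $p\in\CS_1\cup\CS_2$ with $p\nmid q$. Once $K\ge p$, the average of $h_p(s_p)$ tends to $0$, and (iv) with $g=f_K$ gives \eqref{E:Liminf}. If there is no such $p$, then $f_K=1$ on $\CR$ for large $K$, because a large prime outside $\CS_1\cup\CS_2$ does not occur in any value of $R$. Then $\mathcal A(f)$ tends to $0$ or $1$, and \eqref{E:Liminf} holds again.
\end{proof}

\subsection{Proof plan for Proposition~\ref{P:Ratios}}
The difficult part is (ii). Call a horizontal line in $\Z^2$ a \emph{row}. Each $\pi\in\Z^2\setminus\{0\}$ gives a change of variables (Lemma~\ref{L:Identity}) that turns $f(R)$ into a correlation between $f\circ P_1$ on one row and a translate of $f\circ P_2$ on another. These changes of variables do not commute. Applying two of them in the two possible orders leads to the same row, but with different translations. After the Cauchy--Schwarz inequality and a Fourier expansion along rows, the discrepancy appears as the phase of a bilinear exponential sum.

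In Section~\ref{S:Exp} we construct a distribution for $\pi$ that makes this sum small off a thin set of major arcs. The price is that the index of the row must contain a large supply of primes, so the rows form a sparse set. We keep this set of polynomial density with a small exponent by choosing the primes at random. In Section~\ref{S:Rows} we show that on such rows an aperiodic function has little Fourier mass on the major arcs. These two results are combined in Section~\ref{S:Aperiodic}. Parts (iii) and (iv) follow from a concentration estimate in Section~\ref{S:Pretentious}.

\section{Background and preparation}

\subsection{Quadratic orders}
Let $P=m^2+\tau mn+\nu n^2$ be irreducible, with $\tau,\nu\in\Z$, and let $\omega^2=\tau\omega-\nu$. We identify $\Z^2$ with $A:=\Z[\omega]$ through $(m,n)\mapsto m+n\omega$, so that $P$ is the norm $\CN w=w\bar w$. Let $A_\Q:=A\otimes\Q$ and $A_\R:=A\otimes\R$. For $\xi\in A_\R$, let $|\xi|$ be the larger of the absolute values of its two complex embeddings. This norm is submultiplicative, and it is at least $1$ on $A\setminus\{0\}$. Put
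\[
\psi(m+n\omega):=e(n),\qquad m,n\in\R.
\]
The character $w\mapsto\psi(\xi w)$ is trivial on $A$ if and only if $\xi\in A$.

We use three elementary bounds, valid for each $\eta>0$. The form $P$ has $O(d^{1+\eta})$ zeros modulo $d$. For fixed $n$, the polynomial $P(\cdot,n)$ has $O(d^{1/2+\eta})$ roots modulo $d$, uniformly in $n$. On $[-Y,Y]^2$, the form $P$ takes each value $O(Y^\eta)$ times.

\begin{lemma}\label{L:Identity}
With the notation \eqref{E:Forms}, let $P_3(r,s):=(\nu_1-\nu_2)rs+(\tau_2\nu_1-\tau_1\nu_2)s^2$, and put $x:=P_3/P_1$ and $y:=P_2/P_1$. Products and conjugates are taken in the order of $P_1$.
\begin{enumerate}[\upshape(i)]
\item For non-zero $\pi$ and $(m,n)$ in $\Q^2$,
\[
R\big(\pi\cdot(m+n\omega)\big)=\frac{\kappa\,P_1(m,n)}{y(\pi)\,P_2\big(m-nx(\pi)/y(\pi),\,n/y(\pi)\big)}.
\]
\item There is $c_0\in\Q^\times$ such that for every real $t$ the kernel $e\big(t(x(\pi')y(\pi)-x(\pi)y(\pi'))\big)$ equals $\psi(c_0t\vartheta/\vartheta')$ times unimodular functions of $\pi$ alone and of $\pi'$ alone. Here $\vartheta:=\pi/\bar\pi$ and $\vartheta':=\pi'/\bar\pi'$.
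\end{enumerate}
\end{lemma}
\begin{proof}
In the order of $P_i$, the product of $(r,s)$ and $(m,n)$ is $(rm-\nu_isn,\ sm+(r+\tau_is)n)$. From this one checks that the product of $\pi$ and $(m,kP_2(\pi))$ in the first order is the same vector as the product of $\pi$ and $(m-kP_3(\pi),kP_1(\pi))$ in the second. Evaluating $P_1$ and $P_2$ at this vector gives (i).

The determinant of the coefficients of $P_1,P_2,P_3$ is, up to sign, the resultant of $P_1$ and $P_2$. So these three forms are linearly independent. Every quadratic form in $\pi$ is a combination of $P_1(\pi)$ and the two coordinates of $\pi^2$. Hence $x$ and $y$ are affine functions of $\vartheta=\pi^2/P_1(\pi)$ with independent linear parts. Up to functions of one variable, the expression in (ii) is therefore a non-zero alternating bilinear form in $\vartheta,\vartheta'$. Any such form is a multiple of the $\omega$-coordinate of $\vartheta\bar\vartheta'=\vartheta/\vartheta'$.
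\end{proof}

\subsection{Prime elements}
A \emph{prime element} is a $\rho\in A$ such that $p=|\CN\rho|$ is a prime not dividing the discriminant of $P$. Then $\rho A$ and $\bar\rho A$ are distinct prime ideals of index $p$. For fixed $n$, the condition $\rho\mid m+n\omega$ places $m$ in one residue class modulo $p$.

We need two classical facts (see \cite[Chapters~5 and 6]{IK}). The first follows from the prime ideal theorem for ray classes and the unit theorem, and the second from Selberg's sieve applied to the values of $P$.
\begin{enumerate}[(P1)]
\item For fixed $W\in\N$ and large $X$, there are $\gg_WX/\log X$ primes in $(X,2X]$ of the form $|\CN\rho|$ with $\rho\in1+WA$ and $|\rho|\ll_W\sqrt X$.
\item For $d,T\le U^{1/10}$ and $\eta>0$, the number of prime elements with $|\rho|\asymp|\CN\rho|^{1/2}\asymp U$ in a given class modulo $dA$ and a given strip of width $O(U/T)$ is $\ll d^{\eta-2}U^2/(T\log U)$.
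\end{enumerate}

\subsection{Aperiodic multiplicative functions}

\begin{lemma}\label{L:Halasz}
Let $f\in\CM$ be $P$-aperiodic and fix a residue class in $\Z^2$. The sum of $f(P(w))$ over the points of this class in a convex subset of $[-V,V]^2$ is $o(V^2)$ as $V\to\infty$, uniformly in the subset.
\end{lemma}
\begin{proof}
We use Hal\'asz's theorem for ideals \cite{LR}. It states that a completely multiplicative $F$ with $|F|\le1$ satisfies $\sum_{\CN\mathfrak a\le Y}F(\mathfrak a)=o(Y)$, provided that $\sum_{\mathfrak p}(1-\Re F(\mathfrak p)\CN\mathfrak p^{-it})/\CN\mathfrak p$ diverges for every real $t$.

This applies to $F=(f\circ\CN)\overline\Psi$ for every unitary Hecke character $\Psi$ of $A_\Q$. Indeed, suppose that the series converges, and absorb $\CN^{it}$ in $\Psi$. As $f\circ\CN$ is Galois invariant, $\Psi$ is at finite pretentious distance from its Galois conjugate. So the two are equal, since a non-trivial Hecke $L$-function has no pole at $1$. By Hilbert's Theorem~90, $\Psi$ factors through the norm. Thus $\Psi(\mathfrak p)=\chi(\CN\mathfrak p)\CN\mathfrak p^{it'}$ for almost all $\mathfrak p$, and $f$ is $P$-pretentious, a contradiction.

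It suffices to treat a residue class $w_0$ modulo an integer $q$ in the maximal order, with a weight $\phi(w/V)$, where $\phi$ is continuous and compactly supported in $A_\R^\times$. Write $(w)=(w_0,q)\,\mathfrak a$ and collect the terms with the same $\mathfrak a$. By Fourier expansion on the idele class group, the resulting weight of $\mathfrak a$ is uniformly approximated by combinations of boundedly many functions $\Psi(\mathfrak a)\phi_1(\CN\mathfrak a/V^2)$, with bounded coefficients and $\phi_1\in C_c^1(0,\infty)$. Partial summation completes the proof.
\end{proof}

\section{Exponential sums over elements of norm one}\label{S:Exp}

In this section $A$ is the order of $P_1$. We fix $W\in\N$ and $\eta\in(0,1/100)$, and take $X$ large in terms of $P_1,W,\eta$.

\subsection{The random multiplier}
By (P1) and the pigeonhole principle, for each large $Y$ we can fix a set $\mathcal P(Y)\subset1+WA$ of at least $Y^{1-5\eta}$ prime elements, with distinct absolute norms in $(Y,2Y]$, such that
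\begin{equation}\label{E:Close}
|\rho|\ll\sqrt Y\quad\text{and}\quad|\rho/\rho'-1|\le Y^{-2\eta}\qquad(\rho,\rho'\in\mathcal P(Y)).
\end{equation}
Let
\begin{gather*}
H:=\exp(\log^7X),\qquad X_1:=X,\qquad X_2:=H,\qquad X_{j+1}:=X_j^2\quad(j\ge2),\\
u_j:=\lceil\log X_j\rceil,\qquad k_1:=\lfloor X^{2/3}\rfloor,\qquad k_j:=\lfloor X_j^\eta\rfloor\quad(j\geq2).
\end{gather*}
An \emph{array of level $j$} consists of $u_j$ disjoint subsets of $\mathcal P(X_j)$ of size $k_j$, called blocks. Suppose that one array of each level is given, and let $D_j$ be the product of the absolute norms of its elements. In each block of level $j$ choose a uniformly random ordered pair $(\rho,\rho')$ of distinct elements, and let $\beta_j$ be the product of the $u_j$ elements $\rho\bar\rho'$.

At level $1$ we need three more factors. Given $h$ disjoint pairs $\{\rho,\rho'\}\subset\mathcal P(X)$, order each pair at random and multiply the elements $\rho\bar\rho'$. We call the result a \emph{cube of dimension $h$}. It takes $2^h$ values, all of the same norm. Let $\mu_0,\mu_1,\mu_2$ be cubes of dimensions $\lceil\log^5X\rceil$, $\lceil\log^3X\rceil$, $\lceil\log^3X\rceil$, which share no prime element with each other or with the array. All these random choices are independent. Put
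\[
\gamma^{(1)}:=\mu_0\mu_1\mu_2\beta_1,\qquad\gamma^{(j)}:=\beta_j\quad(j\ge2),\qquad\gamma:=\gamma^{(1)}\cdots\gamma^{(J)}.
\]
We write $\theta(w):=w/\bar w=w^2/\CN w$, and $\theta_j:=\theta(\gamma^{(j)})$.

Note that $\gamma\in1+WA$ and that $\CN\gamma$ is squarefree. By \eqref{E:Close}, $\gamma$ is a rational integer times $1+O(X^{-\eta})$, and $|\theta_j^{\pm1}|\le1+X_j^{-\eta}$.

Call a divisor of $D_j$ \emph{large} if it omits at most a proportion $(\log X_j)^{-1/2}$ of the prime factors of $D_j$.

\begin{proposition}\label{P:Exp}
Let $J\ge1$ and $\xi\in A_\R$, and suppose that
\[
|\E\,\psi(\xi\theta_1\cdots\theta_J)|\ge\sum_{j\le J}\frac1{\log X_j}.
\]
Then there are a positive integer $q\le H$, a large divisor $D$ of $D_J$, and $\lambda\in(D/q)A$, with
\[
|\xi-\lambda|\le H\prod_{2\le j\le J}(1+X_j^{-\eta})\le2H.
\]
\end{proposition}

What matters is that $H$ does not depend on $J$.

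\subsection{A divisibility lemma}

\begin{lemma}\label{L:Cover}
Let $\lambda\in A_\Q$. Suppose that with probability at least $(\log X_j)^{-3}$ the element $\lambda\theta(\beta_j)$ is integral at all prime ideals dividing $D_j$. Then $\lambda/D$ is integral at these prime ideals for some large divisor $D$ of $D_j$.
\end{lemma}
\begin{proof}
Let $\mathcal E$ be the event in question. A given prime ideal divides the numerator $\beta_j$ of $\theta(\beta_j)$ with probability at most $1/k_j<\PP(\mathcal E)$. Hence $\lambda$ is integral at all prime ideals dividing $D_j$. If $\rho$ is the first member of a pair for some outcome in $\mathcal E$, then $\bar\rho$ divides $\lambda$. If it is the second member, then $\rho$ divides $\lambda$. Suppose that in the $i$-th block $s_i$ elements never come first and $s_i'$ never come second. Then
\[
\PP(\mathcal E)\le\prod_{i\le u_j}\frac{(k_j-s_i)(k_j-s_i')}{k_j(k_j-1)}\le2\exp\Big(-\frac1{k_j}\sum_i(s_i+s_i')\Big).
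\]
So $\rho\bar\rho$ divides $\lambda$ for all but $4k_j\log\log X_j$ of the $u_jk_j$ elements of the array.
\end{proof}

\subsection{Proof of Proposition~\ref{P:Exp} for $J=1$}
We first claim that for every $\lambda\in A$,
\begin{equation}\label{E:Test}
|\E\,\psi(\lambda\theta(\beta_1)\mu_1^2\mu_2^2)|\le\PP(\lambda\theta(\beta_1)\in A)+X^{-1/7}.
\end{equation}
Fix $\beta_1$ with $\lambda\theta(\beta_1)\notin A$. Then $\lambda\theta(\beta_1)=\lambda'/\varphi$, where $\varphi$ is the product of a non-empty set of the $2u_1$ prime factors of $\bar\beta_1$, and $\lambda'\in A$ is coprime to $\varphi$. The matrix $(\psi(\lambda'ww'/\varphi))_{w,w'\in A/\varphi A}$ has orthogonal rows. Hence the average over $\mu_1,\mu_2$ is at most
\[
|\CN\varphi|^{1/2}\big(c_1(\varphi)+c_2(\varphi)\big),
\]
where $c_i(\varphi)$ is the probability that two independent copies of $\mu_i^2$ agree modulo $\varphi$.

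A non-zero difference of two values of $\mu_i^2$ has $O(\log^4X)$ prime ideal factors. So if $\varphi$ is formed from $s$ specified positions among the $2u_1$, the mean of $c_i(\varphi)$ over $\beta_1$ is at most $2^{-\log^3X}+O(k_1^{-1}\log^4X)^s$. Summing over all sets of positions, we obtain the bound
\[
2\sum_{s\ge1}\binom{2u_1}{s}(2X)^{s/2}\Big(2^{-\log^3X}+O(X^{-2/3}\log^4X)^s\Big)\le X^{-1/7}.
\]
This proves \eqref{E:Test}.

Let $E:=\CN(\mu_1\mu_2)$, a fixed integer of size $\exp(O(\log^4X))$. Cut $A_\R/EA$ into $O(E^2X^2)$ cells of diameter at most $1/X$. Let $\tilde\mu_0$ be a copy of $\mu_0$ that is conditionally independent of it given the cell containing $\xi\theta(\mu_0)$. The probability that $\tilde\mu_0=\mu_0$ is at most the number of cells divided by $2^{\log^5X}$, which is less than $1/X$. By the Cauchy--Schwarz inequality,
\[
(\log X)^{-2}\le\E\,\psi\big(\xi\zeta\,\theta(\mu_1\mu_2\beta_1)\big),\qquad\zeta:=\theta(\mu_0)-\theta(\tilde\mu_0).
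\]
By construction $\xi\zeta=E\lambda_0+\beta$ with $\lambda_0\in A$ and $|\beta|\le1/X$. Also $E\theta(\mu_1\mu_2)=\mu_1^2\mu_2^2$. So \eqref{E:Test} shows that for some outcome with $\zeta\ne0$ we have $\PP(\lambda_0\theta(\beta_1)\in A)\ge(\log X)^{-3}$. By Lemma~\ref{L:Cover}, $\lambda_0\in DA$ for a large divisor $D$ of $D_1$.

The numerator and denominator of $\zeta$ have size $\exp(O(\log^6X))$. Hence $|1/\zeta|\le H$, and $1/\zeta\in q^{-1}A$ for some $q\le H$. Thus $\lambda:=E\lambda_0/\zeta$ has the required properties.\qed

\subsection{The inductive step}
Let $J\ge2$. There is a set $\mathcal E$ of values $\theta$ of $\theta_J$, of probability at least $1/\log X_J$, for which $\xi\theta$ satisfies the hypothesis with $J-1$ in place of $J$. For $\theta\in\mathcal E$ let $q_\theta,D_\theta,\lambda_\theta$ be the resulting data. Then $\lambda_\theta/\theta$ is within the required distance of $\xi$.

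We claim that $\lambda_\theta/\theta$ does not depend on $\theta\in\mathcal E$. The difference of two such elements has size at most $4H$. It lies in $(g/d)A$, where $g:=(D_\theta,D_{\theta'})\ge\exp(k_{J-1})$ and $d$ is an integer with $d\le H^2(2X_J)^{4u_J}$. Since $\log(4Hd)\ll\log^2X_J$, which is much smaller than $k_{J-1}$, the difference is zero.

Let $\lambda$ be the common value. The primes dividing $D_J$ exceed $H$, so $\lambda\theta=\lambda_\theta$ is integral at them for every $\theta\in\mathcal E$. Lemma~\ref{L:Cover} gives a large divisor $D$ of $D_J$ with $\lambda/D$ integral at these primes. At all other primes $\theta$ and $D$ are units. Hence $\lambda\in(D/q_\theta)A$ for any $\theta\in\mathcal E$.\qed

\begin{corollary}\label{C:Bilinear}
Let $\eps>0$, let $X$ be large also in terms of $\eps$, and let $\gamma'$ be an independent copy of $\gamma$. Suppose that the kernel $\psi(\xi\theta(\gamma)/\theta(\gamma'))$ has norm greater than $\eps$ as an operator between the associated $L^2$ spaces. Then the conclusion of Proposition~\ref{P:Exp} holds for $\xi\zeta$, where $\zeta$ is a difference of two values of $1/\theta(\gamma')$. Moreover, $\CN\zeta$ lies in a finite subset of $\Q^\times$ that depends only on the data of level $1$.
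\end{corollary}
\begin{proof}
We can fix the factors of $\gamma'$ of level at least $2$ so that the norm still exceeds $\eps$. The fourth power of the norm is at most the mean of $|\E_\gamma\psi(\xi\zeta\theta(\gamma))|^2$, where $\zeta=1/\theta(\gamma')-1/\theta(\gamma'')$ and $\gamma',\gamma''$ have independent factors of level $1$. These factors coincide with probability less than $\eps^4/2$. So $|\E_\gamma\psi(\xi\zeta\theta(\gamma))|\ge\eps^2/2$ for some $\zeta\ne0$, and Proposition~\ref{P:Exp} applies. The higher levels contribute to $\zeta$ a factor of norm $1$.
\end{proof}

\section{Multiplicative functions on sparse families of rows}\label{S:Rows}

In this section $P$ is either of $P_1,P_2$, and $A$ is its order.

\begin{definition}
Fix $\delta>0$ and $C\ge1$. A random non-zero integer $n$ is \emph{spread} if
\[
\PP(d\mid n)\le Cd^{\delta^2-1}\quad\text{for all }d\in\N.
\]
It is \emph{admissible at scale $M$} if $M/C\le|n|\le M$ and $n=kn'$, where $n'$ is spread and $k$ is independent of $n'$ and uniform on the integers in $(M^\delta,2M^\delta]$. We let $\FM(n)$ be the set of $\alpha\in\T$ within $C/M$ of a fraction whose denominator divides $n$ and is at most $M^{2\delta}$.
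\end{definition}

\begin{proposition}\label{P:Rows}
Let $W\in\N$ and $\eps>0$, let $\delta$ be small in terms of $P,W,\eps$, and let $C\ge1$ be arbitrary. Let $M\to\infty$ along a sequence. For each $M$, let $n$ be admissible at scale $M$, let $n_*$ be spread and defined on the same probability space, and let $\CI$ be the set of integers $m\equiv1\pmod W$ in a subinterval of $[-CM,CM]$ of length $M$. Let $F\colon A\to\U$, which may depend on $M$, satisfy the following.
\begin{enumerate}[\upshape(a)]
\item For each prime element $\rho$ with $|\CN\rho|\le M^{1/10}$ there is $c(\rho)\in\U$ such that $F(\rho w)=c(\rho)F(w)$ for all $w$.
\item The sum of $F$ over the points of a fixed residue class in a convex subset of $[-V,V]^2$ is $o(V^2)$, uniformly in the subset and in $V\ge M^{1/2}$.
\end{enumerate}
Then $S_F(\alpha,n):=\E_{m\in\CI}F(m,n)e(-\alpha m)$ satisfies
\[
\limsup_M\E\,M\int_{\FM(n_*)}|S_F(\alpha,n)|^2\,d\alpha\le\eps\qquad\text{and}\qquad\limsup_M\E|S_F(0,n)|\le\eps.
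\]
\end{proposition}

We start from the bilinear decomposition of Daboussi and K\'atai \cite{K}. Bilinear sums with one coordinate restricted to a thin set go back to Fouvry and Iwaniec \cite{FI}.

\subsection{Reduction to bilinear sums}
The function $|S_F(\cdot,n)|$ is $2\pi M$-Lipschitz, so $|S_F(0,n)|^3\ll M\int_{\FM(1)}|S_F|^2$. Hence, after decreasing $\eps$, it is enough to prove the first bound. We detect the congruence on $m$ by additive characters. This costs a factor $O(W^2)$, replaces $n_*$ by $Wn_*$, and allows denominators $q\ll M^{2\delta}$. So we may take $\CI$ to be a full interval, and it suffices to bound the upper limit by $O_P(1/\log(1/\delta))$.

By (P1), choose prime elements $\rho$ with distinct absolute norms $p\in(M^{\sqrt\delta},M^{1/10}]$, with $|\rho|\ll\sqrt p$, and with $L:=\sum1/p\gg_P\log(1/\delta)$. On every row, the usual variance computation gives
\[
\E_{m\in\CI}\Big|1-\frac1L\sum_\rho\mathbf 1_{\rho\mid m+n\omega}\Big|^2\ll\frac1L+o(1).
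\]
Given $\eps'>0$, divide these elements into $O_{\eps'}(\log M)$ groups, in each of which $|\rho/\rho_0-1|\le\eps'$ for some member $\rho_0$. For a given group put $U:=|\rho_0|$, $V:=M/U$, and
\[
b(w):=F(w)\mathbf 1_{\rho_0w\in\CI\times[-2M,2M]},\qquad G(w):=\log M\sum_{\rho\mid w}c(\rho)\,b(w/\rho),
\]
where $\rho$ runs over the group. By (a), on each row $|n|\le M$ the function $F\mathbf 1_\CI$ differs from $(L\log M)^{-1}\sum_{\text{groups}}G$ by a function with squared $\ell^2$ norm $(O(1/L)+O_C(\eps')+o(1))M$. The term $O_C(\eps')$ comes from the $m$ near the endpoints of $\CI$. We may let $\eps'\to0$ at the end. So by Parseval's identity it suffices to prove that, uniformly in the group and in $|t_0|\le C$,
\begin{equation}\label{E:Goal}
\E\sum_{q\mid n_*,\ q\ll M^{2\delta}}\ \sideset{}{^*}\sum_a\Big|S\Big(\frac aq+\frac{t_0}M,n\Big)\Big|^2\to0,\qquad S(\alpha,n):=\frac1M\sum_{m\in\Z}G(m,n)e(-\alpha m).
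\end{equation}
For the rest of the section, constants may depend on everything except $M$.

Write $\E_\rho$ for $U^{-2}\log M$ times the sum over the group. By (P2) this measure has mass $O(1)$. Define Fourier transforms on $\T^2$ by $\wh G(\xi):=M^{-2}\sum G(w)e(-\xi\cdot w)$ and $\wh b(\xi):=V^{-2}\sum b(w)e(-\xi\cdot w)$. Then
\begin{equation}\label{E:Hat}
\wh G(\xi)=\E_\rho\,c(\rho)\,\wh b(\rho^\top\xi),\qquad S(\alpha,n)=M\int_\T\wh G(\alpha,\beta)e(\beta n)\,d\beta,
\end{equation}
where $\rho^\top$ is the transpose of multiplication by $\rho$. If $\rho=r+s\omega$, then $\rho^*:=\rho^\top(0,1)=(s,r+\tau s)$ is a primitive vector of length $\asymp U$, and $\rho\mapsto\rho^*$ is unimodular.

Given $q$, define the \emph{height} of $\beta$ to be the minimum of $l(1+|t|)$ over all representations $\beta=\beta_0+t/M$ in which $q\beta_0$ is rational with denominator $l$. Let $T_*\asymp M^{5\delta}$ be a power of $2$. A representation with $l(1+|t|)<T_*$ is unique if it exists. For dyadic $T<T_*$, let $S_T$ be the part of the integral in \eqref{E:Hat} where the height lies in $[T,2T)$, and let $S_{T_*}$ be the rest. With $\alpha=a/q+t_0/M$ and $Q$ dyadic, put
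\[
\Sigma(Q,T):=\E\sum_{q\sim Q,\ q\mid n_*}\ \sideset{}{^*}\sum_a|S_T(\alpha,n)|^2,\qquad
\Sigma_0(Q,T):=\sum_{q\sim Q}\ \sideset{}{^*}\sum_aM\int|\wh G(\alpha,\beta)|^2\,d\beta,
\]
the integral being over the same $\beta$ as in $S_T$.

\subsection{Passing from sparse rows to all rows}
We claim that
\begin{equation}\label{E:Sparse}
\Sigma(Q,T)\ll(QT)^{8\delta}\,\Sigma_0(Q,T).
\end{equation}
Drop the condition $q\mid n_*$, fix $a/q$, and let $Z:=4QT$. By the divisor bound, $n$ takes each value with probability $O(M^{2\delta^2-1})$. If $Z\ge M^{\delta/4}$, Parseval's identity now gives \eqref{E:Sparse}.

Let $Z<M^{\delta/4}$. Each relevant $\beta$ is within $Z/M$ of a fraction $\beta_0$ of denominator $d(\beta)\le Z$. Fix $n'$, and apply Parseval's identity on $n'\Z$ to get
\[
\E_k|S_T(\alpha,kn')|^2\ll M\int_0^{1/|n'|}\Big|\sum_{j\bmod n'}\wh G(\alpha,\beta+j/n')\Big|^2d\beta,
\]
where only the relevant points $\beta+j/n'$ are included. As $Z^3|n'|/M=o(1)$, the fractions $\beta_0$ attached to these points are distinct, and $n'\beta_0$ is the same modulo $1$ for all of them. This fixes $d/(d,n')$, where $d$ is the denominator. So there are at most $\Gamma(n'):=\#\{d'\le Z\colon d'\mid n'\}$ denominators, and each $d$ occurs at most $(d,n')$ times. The Cauchy--Schwarz inequality with weights $(d,n')$ gives
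\[
\E_k|S_T(\alpha,kn')|^2\ll M\int\Gamma(n')\,(d(\beta),n')\,|\wh G(\alpha,\beta)|^2\,d\beta.
\]
Since $n'$ is spread, for $d\le Z$ we have
\[
\E\,\Gamma(n')(d,n')\le\sum_{d_1\mid d}\sum_{d_2\le Z}d_1\PP([d_1,d_2]\mid n')\ll Z^{2\delta^2}\sum_{d_1\mid d}\sum_{d_2\le Z}\frac{(d_1,d_2)}{d_2}\ll Z^{3\delta^2}.
\]
This proves \eqref{E:Sparse}.

\subsection{Large heights}
Next we show that
\begin{equation}\label{E:Dense}
\Sigma_0(Q,T)\ll\frac{(QT)^\delta}T\quad(T<T_*),\qquad\Sigma_0(Q,T_*)\ll\frac{Q^2\log M}{T_*}.
\end{equation}
Tile $\T^2$ by squares of side $\asymp1/V$. By the large sieve, the suprema of $|\wh b|^2$ on these squares have sum $O(1)$. Also $|\wh G(\xi)|^2\ll\E_\rho|\wh b(\rho^\top\xi)|^2$. Since $\rho^*$ is primitive and $U=o(V)$, for given $\rho$ and $\alpha$ the set of $\beta$ for which $\rho^\top(\alpha,\beta)$ lies in a given square has measure $O(1/M)$. So it suffices to fix a square, and bound the sum over $a/q$ of the mass of those $\rho$ for which $\rho^\top(\alpha,\beta)$ lies in it for some relevant $\beta$.

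Let $T<T_*$. The point $\xi_0:=(a/q,\beta_0)$ has order $d=ql\le4QT$. As $|\CN\rho|$ is a prime larger than $d$, the map $\rho^\top$ permutes the points of order $d$. The point $\zeta_0:=\rho^\top\xi_0$ is within $O(T/V)$ of the square, so it is determined by the square. Thus $d$ is determined, and each $\rho$ occurs for at most one $a/q$.

Fix a factorization $d=ql$. The relation $q\zeta_0=(q\beta_0)\rho^*$ places $\rho^*$ in one of at most $l$ classes modulo $l$. The square also determines $t\rho^*/U$ up to $O(1)$, and $1+|t|\asymp T/l$. This places $\rho^*$ in a strip of width $O(Ul/T)$. By (P2), these $\rho$ have mass $O(l^{\delta/2}/T)$. Summing over the factorizations gives the first bound.

Let $T=T_*$ and fix $a/q$. Suppose that $Z$ elements $\rho$ occur, with $Z$ larger than a suitable constant. Fix one of them, with its $\beta$. For any other one $\rho'$, with its $\beta'$, we have $q\beta\rho^*\equiv q\beta'\rho'^*+O(q/V)$ modulo $\Z^2$. Taking determinants with $\rho'^*$ gives
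\[
\|q\beta h\|\ll qU^2/M,\qquad h:=\det(\rho^*,\rho'^*)\ll U^2.
\]
Each $h$ arises from $O(1)$ elements $\rho'$, so there are $\gg Z$ non-zero values of $h$. Let $j_h$ be the integer nearest to $q\beta h$. Since $qU^4=o(M)$, we have $j_hh'=j_{h'}h$ for any two of these values. Thus all $j_h/h$ equal a single fraction, of denominator $l$ say, and $l$ divides each $h$. Hence $l\ll U^2/Z$, and some $|h|\gg Zl$. So $\beta=\beta_0+t/M$ with $q\beta_0$ of denominator $l$ and $|t|\ll U^2/(Zl)$. The height of $\beta$ is then $O(U^2/Z)$, which forces $Z\ll U^2/T_*$. This gives the second bound.

\subsection{Small heights}
Here we use that $q$ rarely divides $n_*$. We claim that
\begin{equation}\label{E:Flat}
\Sigma(Q,T)\ll Q^{-1/10}\qquad(T\le Q^{1/40}).
\end{equation}
For $d\le4QT$, $|t|\le2T$, and $s\in\R^2$, define functions on $A/dA$ by
\[
G_{d,t}(w):=\sum_\xi\wh G\big(\xi+(t_0,t)/M\big)e(\xi\cdot w),\qquad b_{d,s}(w):=\sum_\xi\wh b(\xi+s/V)e(\xi\cdot w),
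\]
where $\xi$ runs over the points of order $d$. By the Cauchy--Schwarz inequality in $l,t$ and Parseval's identity in $m$,
\begin{equation}\label{E:Gdt}
\sideset{}{^*}\sum_a|S_T(\alpha,n)|^2\ll T^2\sum_{l\le2T}\int_{-2T}^{2T}\E_{m\bmod ql}|G_{ql,t}(m,n)|^2\,dt.
\end{equation}
By \eqref{E:Hat}, $G_{d,t}(w)=\E_\rho c(\rho)b_{d,s(\rho)}(\rho^{-1}w)$ with $|s(\rho)|\ll T$. Let $b_d^*(w)$ be the supremum of $|b_{d,s}(w)|^2$ over this range of $s$, and let $B_d$ be its mean on $A/dA$.

We need two facts about $b_d^*$. First, by M\"obius inversion $b_{d,s}(w)$ is a signed sum, over the divisors of $d$, of bounded averages on residue classes. So $b_d^*\ll Q^\delta$. Second,
\[
\sum_{d\le4QT}B_d\ll1.
\]
To see this, use Sobolev's inequality to bound the supremum in $s$ by the integrals of the squared derivatives of order at most two. A derivative only multiplies $b$ by a bounded function. The discs of radius $O(T/V)$ about the points $\xi$ are disjoint, so Parseval's identity on $A/dA$ and on $\T^2$ gives the bound.

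By (P2), each class of $\rho$ modulo $d$ has mass $O(Q^\delta d^{-2})$. The ideal generated by $w$ in $A/dA$ has index dividing $(P(w),d^2)$. Therefore
\[
|G_{d,t}(w)|^2\ll\E_\rho\,b_d^*(\rho^{-1}w)\ll Q^\delta\min\big(1,(P(w),d^2)B_d\big).
\]
For every $n$, the proportion of $m$ with $(P(m,n),d^2)>Q^{1/2}$ is $O(Q^{\delta-1/4})$. So, uniformly in $n$,
\[
\E_m|G_{d,t}(m,n)|^2\ll Q^{2\delta}(Q^{1/2}B_d+Q^{-1/4}).
\]
Insert this in \eqref{E:Gdt}, multiply by $\PP(q\mid n_*)\ll Q^{\delta^2-1}$, and sum over $q\sim Q$. We get $\Sigma(Q,T)\ll T^4Q^{-1/5}$, which proves \eqref{E:Flat}.

\subsection{Proof of Proposition~\ref{P:Rows}}
The left side of \eqref{E:Goal} is at most $\sum_Q(\sum_T\Sigma(Q,T)^{1/2})^2$. By \eqref{E:Sparse} and \eqref{E:Dense}, $\Sigma(Q,T_*)\ll M^{-\delta/2}$. Together with \eqref{E:Flat}, they also give $\Sigma(Q,T)\ll(QT)^{-1/100}$ for all $T<T_*$. For fixed $Q$ and $T$, only values of $\wh b$ within $O(1/V)$ of points of bounded order are involved. These tend to $0$ by (b) and partial summation, so $\Sigma(Q,T)\to0$. Dominated convergence now gives \eqref{E:Goal}.\qed

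\section{The random ratios -- Construction and the aperiodic case}\label{S:Aperiodic}

\subsection{The construction}
Fix $K$, $\eps$, and the targets of Proposition~\ref{P:Ratios}. We assume that $K$ exceeds every prime occurring in $\kappa$, the two discriminants, or the resultant of $P_1,P_2$. Put $I:=\lfloor\sqrt K\rfloor$.

For each target, weak approximation gives a primitive $\pi_*\in\Z^2$ with $|R(\pi_*)/s_v-1|_v<\eps$ for $v=\infty$ and all primes $v\le K$. Let $\mathcal B$ be a closed square centered at $\pi_*$, small enough that on a neighborhood of it $P_1P_2\ne0$ and the real inequality persists. Let $W$ be a power of $\prod_{p\le K}p$ such that $|W|_p\le\eps$ for $p\le K$ and, for every target, the $p$-adic inequalities persist on $\pi_*+W\Z^2$.

Next choose $\delta$ so that Proposition~\ref{P:Rows} holds for both forms. Let $\eta:=\delta^2/10$, take $X$ large in terms of all of the above, and fix the data of level $1$ in Section~\ref{S:Exp}. The only remaining parameter is $J$, which tends to infinity. Constants may depend on everything but $J$, except that those in error terms involving $\eps$ or $K$ depend only on $R$.

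Choose the arrays of levels $2,\dots,J$ independently and uniformly at random. Let $D_0$ be the product of the absolute norms of all prime elements used at level $1$, and put
\[
N:=WD_0^ID_2\cdots D_J,\qquad B:=\exp(k_J).
\]
By \eqref{E:Close}, $N\asymp N_0$ for a deterministic $N_0$. Since $\log D_j\asymp k_j\log^2X_j$ for $j\ge2$, we have
\begin{equation}\label{E:Sizes}
B=N^{o(1)},\qquad|\gamma|=B^{o(1)},\qquad D=N^{1-o(1)}\ \text{ for each large divisor $D$ of $D_J$}.
\end{equation}
Given the arrays, take independent copies $\gamma_1,\dots,\gamma_I$ of $\gamma$. Take also independent uniform points $\varpi_1,\dots,\varpi_I$ of $B\mathcal B\cap(\pi_*+W\Z^2)$. In the notation of Lemma~\ref{L:Identity}, put
\[
\pi_i:=\varpi_i\gamma_i,\qquad x_i:=x(\pi_i),\qquad y_i:=y(\pi_i).
\]
Then $\pi_i\equiv\pi_*\pmod W$, and $\pi_i$ is a rational multiple of $\varpi_i(1+O(X^{-\eta}))$. So $R(\pi_i)$ satisfies the same inequalities as $R(\pi_*)$, and $x_i\ll1$, $|y_i|\asymp1$.

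Define $M$ by $M^{1-\delta}=C_0N_0B^{2I}$, where the constant $C_0$ is common to all the targets. Let $k$ be uniform on the integers in $(M^\delta,2M^\delta]$, and let $m$ be uniform on
\[
\CI:=\{m\equiv1\ (\mathrm{mod}\ W)\colon M/\eps<m\le M/\eps+M\},
\]
both independently of everything else. Finally, put
\begin{equation}\label{E:Def}
n:=kN\prod_{i\le I}\frac{P_2(\pi_i)}{\CN\gamma_i},\qquad(m_i,n_i):=\Big(m-\frac{nx_i}{y_i},\frac n{y_i}\Big),\qquad r_i:=R(\pi_i)\,\frac{P_1(m,n)}{P_2(m_i,n_i)}.
\end{equation}
We have $|n|,|n_i|\asymp M$. We take $C_0$ so large that $|n|$, $|n_i|$, and $|m-m_i|$ are at most $\eps M$.

Let $\Omega$ be the event that no prime of level at least $2$ divides two of the $\CN\gamma_i$, and that $(P_1(\varpi_i),\CN\gamma_i)=1$ for all $i$. It is independent of $k$ and $m$. Its complement has probability
\[
O\Big(I^2\sum_{j\ge2}\frac{u_j}{k_j}+I\sum_{j\ge1}\frac{\log^5X_j}{X_j}\Big)\le\eps.
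\]
On $\Omega$ we have $n/P_2(\pi_i)\in W\Z$, so $n$, $n_i$, and $m-m_i$ all lie in $W\Z$.

We define $\mathbf r_J$ to be $r_1$ conditioned on $\Omega$.

\begin{proof}[Proof of part (i) of Proposition~\ref{P:Ratios}]
By Lemma~\ref{L:Identity}, $r_1=R(\pi_1\cdot(m+n\omega))$. On $\Omega$, both $P_1(m,n)$ and $P_2(m_1,n_1)$ are congruent to $1$ modulo $W$ and equal $(M/\eps)^2(1+O(\eps))$. This gives the asserted approximations, and in particular $r_1\in\CR$. When everything but $m$ is fixed, $r_1$ takes each value at most twice.
\end{proof}

\begin{lemma}\label{L:Spread}
Let $C_1$ be a fixed positive integer, and for each $i$ let $Y_i$ be a specified one of $P_1(\varpi_i)$ and $P_2(\pi_i)$. Conditionally on $\Omega$, any random divisor of $C_1kNY_1\cdots Y_I$ is spread, with a constant independent of $J$. In particular, $n$ and the $n_i$ are admissible at scale $M$.
\end{lemma}
\begin{proof}
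Any $s$ given primes of level $j\ge2$ all divide $D_j$ with probability at most $(u_jk_jX_j^{5\eta-1})^s$. Hence $\PP(d\mid N)\ll d^{7\eta-1}$. Also $\PP(d\mid k)\ll1/d$.

Now fix the arrays and the $\gamma_i$. We claim that
\begin{equation}\label{E:Yi}
\PP\big(d\mid Y_i\text{ and }(P_1(\varpi_i),\CN\gamma_i)=1\big)\ll d^{\eta-1}.
\end{equation}
Consider $Y_i=P_2(\pi_i)$, the other case being simpler. On this event a prime $p\mid\CN\gamma_i$ divides $P_1(\pi_i)$ exactly once. So $\pi_i$ is a non-zero root of $P_1$ modulo $p$, and $p\nmid P_2(\pi_i)$. We may thus assume $(d,\CN\gamma_i)=1$, so that multiplication by $\gamma_i$ permutes the classes modulo $d$. For $d\le B$, \eqref{E:Yi} follows by counting the zeros of $P_2$ modulo $d$. For $d>B$, there are at most $B^{2+o(1)}/d$ non-zero points $\pi$ of size $B^{1+o(1)}$ with $d\mid P_2(\pi)$, and \eqref{E:Yi} follows again.

The $\varpi_i$ are independent. Summing over the $O(d^\eta)$ ways of distributing $d$ among the factors completes the proof.
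\end{proof}

\subsection{Proof of part (ii) of Proposition~\ref{P:Ratios}}
Let $f$ be $P_2$-aperiodic and $F:=f\circ P_2$. By Lemma~\ref{L:Halasz}, $F$ satisfies the hypotheses of Proposition~\ref{P:Rows}. Put $F_i:=f(y_i)F(m_i,n_i)$, so that $f(r_i)=f(\kappa P_1(m,n))\overline{F_i}$. By symmetry in $i$ and the Cauchy--Schwarz inequality,
\begin{equation}\label{E:CS}
|\E\mathbf 1_\Omega f(r_1)|^2\le\E\mathbf 1_\Omega\Big|\frac1I\sum_{i\le I}F_i\Big|^2\le\frac1I+|\E\mathbf 1_\Omega F_1\overline{F_2}|.
\end{equation}
The number
\[
n_*:=\frac n{y_1y_2}=kNP_1(\varpi_1)P_1(\varpi_2)\prod_{i\ge3}\frac{P_2(\pi_i)}{\CN\gamma_i}
\]
does not depend on $\gamma_1$ or $\gamma_2$. We have $n_1=n_*y_2$ and $n_2=n_*y_1$. Since $|m-m_i|\le\eps M$, Parseval's identity shows that on $\Omega$ the average of $F_1\overline{F_2}$ over $m$ is within $O(\eps)$ of
\begin{equation}\label{E:Fourier}
f(y_1/y_2)\,|\CI|\int_0^1S_F(\alpha,n_*y_2)\,\overline{S_F(\alpha,n_*y_1)}\,e\big(\alpha n_*(x_2y_1-x_1y_2)\big)\,d\alpha.
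\end{equation}
Recall also that $|\CI|\int_0^1|S_F|^2\le1$ on every row.

\smallskip
\noindent\textbf{Claim.} \emph{There are constants $C_1\in\N$ and $C$ with the following property. Let $J$ be large, fix all the variables except $\gamma_1,\gamma_2$, and suppose that $n_*\in\Z$. If $\alpha\notin\FM(C_1n_*)$, then the kernel $e(\alpha n_*(x_2y_1-x_1y_2))$, as a function of $\gamma_1,\gamma_2$, has operator norm at most $\eps$.}
\smallskip

Suppose that the norm exceeds $\eps$. We apply Lemma~\ref{L:Identity}(ii) and Corollary~\ref{C:Bilinear}, and absorb $c_0\theta(\varpi_1)/\theta(\varpi_2)$ in $\zeta$. This gives $q\le H$, a large divisor $D$ of $D_J$, and
\[
|\alpha n_*\zeta-\lambda|\le2H,\qquad\lambda\in(D/q)A.
\]
Here $\zeta\in A_\Q$ has size and denominator $N^{o(1)}$, and $\CN\zeta$ lies in a finite subset of $\Q^\times$ that is independent of $J$. In particular $|\zeta|\gg1$.

Write $\zeta=(a_1/a_2)\zeta'$, with $\zeta'\in A$ primitive and $a_1,a_2\in\N$ coprime. Then $a_1^2$ divides the numerator of $\CN\zeta$, so $a_1$ is bounded. The determinant of $\zeta'$ and $\lambda$ is a multiple of $D/q$, and its size is $O(H|\zeta'|)=N^{o(1)}$. By \eqref{E:Sizes} it vanishes. Thus $\lambda=j(D/q)\zeta'$ with $j\in\Z$, and
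\[
\alpha=\frac{ja_2D}{qa_1n_*}+O\Big(\frac1M\Big).
\]
The denominator of this fraction divides $C_1n_*$, where $C_1$ is a common multiple of all possible $qa_1$. By \eqref{E:Sizes} it is at most $k(N/D)B^{O(1)}\le M^{2\delta}$. This proves the claim.

\smallskip
We now split the integral in \eqref{E:Fourier}, enlarging $C$ if necessary. By Lemma~\ref{L:Spread}, Proposition~\ref{P:Rows}, and the Cauchy--Schwarz inequality, the set $\FM(C_1n_*)$ contributes at most $\eps+o(1)$ to $\E\mathbf 1_\Omega F_1\overline{F_2}$.

The rest of \eqref{E:Fourier} is bounded by $1$. We extend it outside $\Omega$ by setting $S_F:=0$ on non-integral rows, and by setting the whole expression to $0$ if $n_*\notin\Z$. Then $\mathbf 1_\Omega$ can be removed at a cost of $\eps$. Since $y_i$ depends on $\gamma_i$ but not on the other multipliers, the average over $\gamma_1,\gamma_2$ is, for each $\alpha$, a bilinear form in the kernel of the claim. So this part contributes at most
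\[
\eps\,\E\,|\CI|\int_0^1\big(\E_{\gamma_2}|S_F(\alpha,n_*y_2)|^2\big)^{1/2}\big(\E_{\gamma_1}|S_F(\alpha,n_*y_1)|^2\big)^{1/2}d\alpha\le\eps.
\]
Hence the right side of \eqref{E:CS} is at most $1/I+O(\eps)+o(1)$, as required.\qed

\section{The random ratios -- The pretentious case}\label{S:Pretentious}

\subsection{A concentration estimate}
The next lemma is the analogue, for our averages, of the concentration estimates of \cite{FKM1,FKM2}. The small primes are handled in the same way as there. The large primes need a different argument, because our distributions are sparse.

\begin{lemma}\label{L:Conc}
Let $(z,Y,j)$ be one of
\[
(P_1(m,n),M,1),\quad(P_2(m_1,n_1),M,2),\quad(P_1(\varpi_1),B,1),\quad(P_2(\pi_1),B,2).
\]
Let $g\in\CM$ satisfy $g(p)=1$ for $p\le K$ and $\Delta_j(g)<\infty$, and write $g(p)=e(\phi_p)$ with $|\phi_p|\le1/2$. Then
\[
\limsup_J\E\mathbf 1_\Omega\Big|g(z)-e\Big(\sum_{p\in\CS_j,\ p\le Y^{1/10}}\frac{2\phi_p}p\Big)\Big|\ll\Delta_j(g)+K^{-1/2}+\eps.
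\]
\end{lemma}
\begin{proof}
\emph{Small primes.} In the first two cases we fix everything except $m$, and call $p$ exceptional if it divides $n$ or $n_1$ respectively. In the last two cases we drop $\mathbf 1_\Omega$, fix everything except $\varpi_1$, and call $p$ exceptional if it divides $\CN\gamma_1$.

Let $\Xi$ be the sum of $1/p$ over the exceptional $p>K$. The primes $p>K$ dividing $N$ have reciprocal sum at most $\eps$. A fixed $p>K$ divides $k\prod_iP_1(\varpi_i)P_2(\pi_i)$ with probability at most $O(I/p)+o(1)$, with an absolute constant. Lemma~\ref{L:Spread} controls the tail of the sum over $p$. Hence the mean of $\Xi$ is $O(I/K+\eps)+o(1)$.

Let $K<p\le Y^{1/10}$. If $p$ is exceptional, it divides $z$ with probability $O(1/p)$. Otherwise, $p^2\mid z$ with probability $O(1/p^2)$, while $p$ divides $z$ exactly once with probability $2/p+O(1/p^2)$ if $p\in\CS_j$, and never if $p\notin\CS_j$. These events are pairwise independent for distinct primes, up to errors $O(Y^{-1/2})$. Computing the mean and variance of the sum of $\phi_p$ over the non-exceptional primes that divide $z$ exactly once, we obtain the asserted bound for the part of $z$ composed of primes up to $Y^{1/10}$.

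\emph{Large primes.} As $|z|\le Y^{2+o(1)}$, at most $20$ prime factors remain. With probability $1-o(1)$ they all lie in $\CS_j$, since any other would divide both coordinates of the argument of $P_j$. Call $p\in\CS_j$ \emph{bad} if $p>Y^{1/10}$ and $|\phi_p|>\eps$. Because $\Delta_j(g)<\infty$, the bad primes have reciprocal sum $o(1)$. It remains to show that $z$ has a bad prime factor with probability $O(\eps+1/K)+o(1)$.

In the first two cases, let $F$ be the indicator function of the $w\ne0$ for which $P_j(w)$ has a bad prime factor. It satisfies hypothesis (a) of Proposition~\ref{P:Rows} with $c(\rho)=1$. The $w$ with $p\mid P_j(w)$ lie in two lattices whose non-zero vectors have length $\gg\sqrt p$. So there are $O(V^2/p)$ non-zero such $w$ in $[-V,V]^2$, and (b) holds. The second bound of Proposition~\ref{P:Rows} gives what we need, the shift from $m$ to $m_1$ costing $O(\eps)$.

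In the last two cases, $\varpi_1$ is primitive with probability $1-O(1/K)-o(1)$. For a bad $p$, the condition $p\mid z$ places $\varpi_1$ in one of two lattices of index $p$. Such a lattice contains $O(B^2/p+1)$ primitive vectors of length $O(B)$. So the bad primes $p\le B^2$ contribute $o(1)$. Finally, if $z$ has a prime factor larger than $B^2$, then for any fixed $\eps'>0$ and large $J$ it has none in $(B^{\eps'},B^{1/10}]$. By the pairwise independence above and Chebyshev's inequality, this has probability $O(1/\log(1/\eps'))+o(1)$. Letting $\eps'\to0$ completes the proof.
\end{proof}

\subsection{Proof of parts (iii) and (iv) of Proposition~\ref{P:Ratios}}
For (iii), let $z:=P_2(m_1,n_1)$. On $\Omega$ we have $z\equiv1\pmod W$, and the modulus of $\chi$ divides $W$. Therefore
\[
f(z)=z^{it}f_K(z)=(M/\eps)^{2it}f_K(z)+O(|t|\eps).
\]
By Lemma~\ref{L:Conc}, $f(z)$ is constant up to an acceptable error in mean. As $R(\pi_1)$ does not depend on $m$, \eqref{E:Def} shows that $|\E f(\mathbf r_J)|$ is at most this error plus the conditional mean of $|S_{f\circ P_1}(0,n)|$. The latter is at most $\eps+o(1)$, by Lemma~\ref{L:Halasz} and Proposition~\ref{P:Rows}.

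For (iv), we have $g(\kappa)=1$, so
\[
g(r_1)=g(\CN\gamma_1)\,g(P_1(\varpi_1))\,\overline{g(P_2(\pi_1))}\,g(P_1(m,n))\,\overline{g(P_2(m_1,n_1))}.
\]
We may assume that $\Delta_1(g)$ and $\Delta_2(g)$ are finite. By Lemma~\ref{L:Conc}, each of the last four factors can be replaced by a unimodular constant that depends only on $g$, $M$, and $B$. Let $Z_J$ be the product of these constants and $\E g(\CN\gamma_1)$; conditioning on $\Omega$ changes this mean by $O(\eps)$. The numbers $M,B$ and the distribution of $\gamma_1$ are the same for all the targets, hence so is $Z_J$.

This completes the proof of Proposition~\ref{P:Ratios}, and with it the proofs of Theorems~\ref{T:Positive}, \ref{T:Param}, and \ref{T:Main}.\qed

\end{document}
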